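\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{introthm}{Theorem}
\newtheorem{introcoro}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\gh}{g_{\mathrm{h}}}
\newcommand{\gs}{g_{\mathrm{s}}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bD}{\mathbf{D}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[The sharp range for viscous bores]{The sharp existence range for gravity driven bores in the shallow free boundary Navier-Stokes equations}
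\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the two-dimensional traveling waves of a shallow viscous layer on an incline, in the scaling for which Stevenson and Tice constructed bores, subject to bounds on the height, velocity, and velocity gradient. Two thresholds in the normal gravity divide the parameter range. There is exactly one ebbing bore up to the first, exactly one surging bore beyond the second, and no bore in between. The gap is occupied by periodic roll waves and ends with a solitary wave. We also construct bores without scaling any physical constant: they exist in sufficiently thin films of any fluid with surface tension, with or without slip, for any ratio of end heights. Both results rest on an exact reduction of the Navier-Stokes system to an ODE.
\end{abstract}

\maketitle

\section{Introduction}

A viscous layer running down a slope can flow uniformly at any depth. A bore is a traveling wave that joins two such flows. Stevenson and Tice~\cite{ST} proved that the free boundary Navier-Stokes equations admit bores when the layer is shallow and the parameters lie in one of two explicit regions. These regions are separated by a large set on which nothing was claimed. Moreover, the construction requires the slip length, the normal gravity, and the surface tension to vary with the depth.

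This paper determines what happens on the remaining set. Bores exist on part of it, and on the rest they are replaced by other waves, all of which we identify. The same method produces bores in thin films whose physical constants are fixed, including under the classical no-slip condition.

\subsection{Traveling waves on an inclined plane}

In a frame moving with speed $\gamma$, the fluid fills $\{0<z<\eta(x)\}$, and its velocity $v$ and pressure $q$ satisfy
\begin{equation}\label{NS}
\begin{cases}
(v-\gamma e_1)\cdot\nabla v+\nabla q-\mu\Delta v=\kappa e_1,\quad \nabla\cdot v=0&\text{for }0<z<\eta,\\
(q-\mu\D v)N=(\bar g\eta-\bar\sigma\mathcal H(\eta))N&\text{for }z=\eta,\\
v_2=0,\quad v_1=\ell\,\pd_zv_1&\text{for }z=0,\\
\int_0^{\eta(x)}(\gamma-v_1)\,dz=Q&\text{for }x\in\R.
\end{cases}
\end{equation}
Here $\D v=\nabla v+\nabla v^{\mathrm t}$, $N=(-\eta',1)$, and $\mathcal H(\eta)=\eta''(1+\eta'^2)^{-3/2}$. The constants are the viscosity $\mu>0$, the components $\kappa>0$ and $\bar g$ of gravity along and normal to the bed, the surface tension $\bar\sigma\ge0$, and the slip length $\ell\ge0$. The last equation is the integrated kinematic condition.

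The shear flow of height $h$ has $\eta=h$, $q=\bar gh$, and $v=(\kappa/\mu)(\ell h+hz-z^2/2)e_1$. Two shear flows, of heights $0<h_-<h_+$, both solve~\eqref{NS} exactly when
\begin{equation}\label{RH}
\gamma=\frac\kappa\mu\Big(\ell(h_-+h_+)+\frac{h_-^2+h_-h_++h_+^2}{3}\Big),\qquad
Q=\frac\kappa\mu h_-h_+\Big(\ell+\frac{h_-+h_+}{3}\Big).
\end{equation}
We always prescribe $h_\pm$ and define $\gamma$ and $Q$ by~\eqref{RH}.

A \emph{wave} is a smooth solution of~\eqref{NS} that is bounded with all its derivatives and has $\inf\eta>0$. We identify waves that differ by a translation. A \emph{bore} is a wave that converges to one of the two shear flows as $x\to-\infty$ and to the other as $x\to+\infty$. Following~\cite{ST}, it is \emph{ebbing} if $\eta(-\infty)=h_-$ and \emph{surging} if $\eta(-\infty)=h_+$.

\subsection{Survey of previous work}

The rigorous theory of viscous traveling surface waves began with Leoni and Tice~\cite{LT}, whose waves are sustained by a moving external force. The bores of Stevenson and Tice~\cite{ST} were the first waves driven by gravity alone, and theirs is the work closest to ours. Abraham and Wheeler~\cite{AW} later obtained global branches of periodic waves for the no-slip problem. We know of no earlier construction, for the full equations, of unforced solitary waves or of bores without slip. The thin film approximation for the time-dependent problem was justified, for small periodic disturbances, by Ueno and Iguchi~\cite{UI}.

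More is known about model equations. Meng and Tice~\cite{MT} constructed bores for the viscous Saint-Venant system with capillarity. Their results cover the parameter regions of~\cite{ST} for small capillarity, part of the surging region for all capillarities, and small amplitudes away from the critical Froude number. In Saint-Venant models, the scenario in which periodic waves appear in a Hopf bifurcation and end in a homoclinic orbit is familiar from local analysis and computation; see Needham and Merkin~\cite{NM,MN}, Balmforth and Mandre~\cite{BM}, and Barker, Johnson, Rodrigues, and Zumbrun~\cite{BJRZ}. Third order equations for thin films are surveyed by Tuck and Schwartz~\cite{TS}. Heteroclinic solutions of equations of this type were found by Kopell and Howard~\cite{KH} and, with the Conley index, by Michelson~\cite{Mi}; see also~\cite{BCDS}.

\subsection{The shallow scaling}

Let $\mu,a>0$, $g,\sigma\ge0$, $A\in(0,1)$, and $H_\pm=(1\pm\sqrt{1-A})/2$. The nondimensional problem of~\cite{ST} is~\eqref{NS} with
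\begin{equation}\label{shallow}
\kappa=4a,\qquad \ell=\frac{\mu}{\ep a},\qquad \bar g=\frac g\ep,\qquad \bar\sigma=\ep\sigma,\qquad h_\pm=\ep H_\pm,
\end{equation}
where $\ep>0$ is small. Then~\eqref{RH} is the parameter tuning of~\cite{ST}, and it gives $\gamma=4+O(\ep^2)$ and $Q=\ep A(1+\ep^2a/3\mu)$. As $\ep\to0$, the function $\rho=\log(\eta/\ep)$ formally solves the shallow water equation
\begin{equation}\label{SW}
\rho''=F(\rho)-G(\rho)\rho',\qquad F=\frac{a}{\mu A}\Big(1-e^\rho-\frac A4e^{-\rho}\Big),\qquad G=\frac1{4\mu}\Big(Ae^{-\rho}-\frac gAe^{2\rho}\Big).
\end{equation}
The zeros of $F$ are $\rho_\pm=\log H_\pm$. Define $H_\star>H_+$ by $\int_{\rho_-}^{\log H_\star}F=0$. For small $\ep$, the main theorem of~\cite{ST} provides an ebbing bore if $g<A^2/H_\star^3$ and a surging bore if $g>A^2/H_-^3$. These are the cases in which $G$ has one sign on $[\rho_-,\log H_\star]$.

\subsection{Statement of the main results and discussion}

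In the scaling~\eqref{shallow}, let $\mathscr W_L$ be the set of waves with
\begin{equation}\label{class}
\eta\le L\ep,\qquad |v|+\ep|\nabla v|\le L.
\end{equation}
No smallness, slow variation, or behavior at infinity is assumed. Solutions of shallow water type have $\nabla v=O(1)$, so~\eqref{class} admits gradients that are larger by a factor $1/\ep$.

\begin{introthm}[Classification of shallow waves]\label{T1}
Fix $\mu,a>0$, $\sigma\ge0$, and $A\in(0,1)$. There is a number $\gs$, depending only on $\mu a$ and $A$, with
\[
\gh:=A^2/H_+^3<\gs<8A
\]
and the following property. Let $g_\star\ge8$ and let $L$ be sufficiently large. For all sufficiently small $\ep>0$ there are thresholds $\gh^\ep=\gh+O(\ep)$ and $\gs^\ep=\gs+O(\ep)$ such that, for every $g\in[0,g_\star]$, the set $\mathscr W_L$ consists of the two shear flows and exactly the following waves.
\begin{enumerate}
\item If $g\le\gh^\ep$: one ebbing bore.
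\item If $\gh^\ep<g<\gs^\ep$: one periodic wave, and waves that approach a translate of it as $x\to+\infty$. One of these tends to the lower shear flow as $x\to-\infty$. The others form a one-parameter family and tend to the upper shear flow.
\item If $g=\gs^\ep$: one solitary wave, which has $\eta>h_-$ and tends to the lower shear flow at both ends, and a one-parameter family of waves that tend to the upper shear flow as $x\to-\infty$ and to an increasingly sparse train of copies of the solitary wave as $x\to+\infty$.
\item If $g>\gs^\ep$: one surging bore.
\end{enumerate}
In particular, $\mathscr W_L$ contains a bore if and only if $g\notin(\gh^\ep,\gs^\ep]$.

For fixed $g\notin[\gh,\gs]$, equation~\eqref{SW} has a heteroclinic solution $\log\mathsf H$, and a translate of the bore satisfies
\begin{equation}\label{limit}
\Big|\frac\eta\ep-\mathsf H\Big|+\Big|\frac{\eta'}\ep-\mathsf H'\Big|\le C\ep e^{-|x|/C},\qquad
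\Big|v-\Big(4-\frac A{\mathsf H}\Big)e_1\Big|+\Big|q-g\mathsf H+2\mu A\frac{\mathsf H'}{\mathsf H^2}\Big|\le C\ep.
\end{equation}
\end{introthm}

Both regions of~\cite{ST} are strictly enlarged for every $A$, since $H_\star>H_+$ and $A^2/H_-^3=64H_+^3/A>8/A$. For instance, when the end heights are in the ratio $3:1$, so that $A=3/4$, the condition $g>36$ for a surging bore improves to $g>\gs$ with $4/3<\gs<6$. The Froude number of~\cite{ST} is $\sqrt{8/g}$. The bores found there are surging when it is below one and ebbing when it is above one, and the critical value is left open.

\begin{introcoro}[Bores at every Froude number]\label{C}
Fix $\mu,a>0$ and $\sigma,g\ge0$. For each $A\in(0,1)$ with $A\le g/8$ there is a surging bore for all small $\ep$. Thus every ratio of end heights is attained when $g\ge8$, including at the critical value $g=8$. When $0<g<8$, both surging and ebbing bores occur, for different values of $A$.
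\end{introcoro}

Our second theorem dispenses with the scaling~\eqref{shallow}. Only the depth is small, and capillarity acts at leading order.

\begin{introthm}[Bores in thin films of a fixed fluid]\label{T2}
Fix $\mu,\kappa,\bar\sigma>0$, $\bar g\in\R$, $\ell\ge0$, and $r\in(0,1)$. For all sufficiently small $h>0$, system~\eqref{NS} has a surging bore with $h_+=h$ and $h_-=rh$.

Set $\delta=(\kappa h^2/\bar\sigma)^{1/3}$, and let $n=3$ if $\ell=0$ and $n=2$ if $\ell>0$. As $h\to0$, after translations and along subsequences, the profiles $s\mapsto\eta(hs/\delta)/h$ converge locally uniformly to a solution of
\begin{equation}\label{lub}
\zeta^n(1+\zeta''')=1+\frac{1-r^n}{1-r}(\zeta-1),\qquad \zeta(-\infty)=1,\quad\zeta(+\infty)=r.
\end{equation}
\end{introthm}

The existence statements above are unconditional. The uniqueness and nonexistence statements of Theorem~\ref{T1} hold within $\mathscr W_L$: we do not exclude waves for which the best constant in~\eqref{class} diverges as $\ep\to0$. We make no claim about uniqueness in Theorem~\ref{T2}, or about dynamical stability.

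The proofs have three ingredients. The first, in Section~\ref{S2}, is the phase portrait of~\eqref{SW} for every $g$. The key fact is that all periodic orbits are hyperbolic and attracting. We prove it by adapting the method of Coppel~\cite{Co}, which compares the two sides of an orbit after a Filippov transformation.

The second, in Sections~\ref{S3} and~\ref{S4}, is an exact reduction of~\eqref{NS} to an ODE. We measure both coordinates in units of the local depth. Since the Stokes operator is scale invariant, the principal part of the problem is then the same constant coefficient operator at every height, and a slow manifold in the sense of Fenichel~\cite{Fe} can be built over an arbitrarily large range of heights. The construction follows the center manifold methods of Mielke~\cite{Mk}, Faye and Scheel~\cite{FS}, and Chen, Walsh, and Wheeler~\cite{CWW}. Smoothness comes from a scale of weighted spaces, as in Vanderbauwhede and van Gils~\cite{VG}.

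The third, in Section~\ref{S5}, is an a priori estimate that places every wave of $\mathscr W_L$ on this manifold.

\subsection{Notation conventions}

We write $\langle\xi\rangle=(1+\xi^2)^{1/2}$ and $\mathbb S=\R\times[0,1]$, with coordinates $(\xi,y)$. We fix $\alpha=1/2$. The H\"older spaces $C^{j,\alpha}$ consist of bounded functions, defined on $\R$ unless $\mathbb S$ is indicated, and $C_0^{4,\alpha}(\mathbb S)$ consists of those that vanish on $\pd\mathbb S$. For any product of such spaces, $\|u\|_\nu$ is the norm of $e^{-\nu\langle\xi\rangle}u$. Constants $C$ do not depend on $\ep$.

\section{Analysis and perturbations of the profile equations}\label{S2}

Until Section~\ref{Slub} we study
\begin{equation}\label{PSW}
\rho''=F(\rho)-G(\rho)\rho'+\ep f(\rho,\rho';\ep,g),\qquad 0\le g\le g_\star.
\end{equation}
Here $f$ is $C^9$ in all its arguments, is compactly supported in the first two, and vanishes at $\p_\pm=(\rho_\pm,0)$. The parameter $\ep\ge0$ is small depending on $f$. When $\ep=0$ we allow every $g\ge0$. We write $\Phi$ for the associated vector field in the $(\rho,\rho')$ plane.

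\subsection{Separatrices}

The function $F$ has simple zeros at $\rho_\pm$, is positive between them, and is negative elsewhere. On the axis $\rho'=0$, the right side of~\eqref{PSW} therefore has the sign of $F$. The only equilibria are $\p_\pm$, and $\p_-$ is a saddle. At $\p_+$ the linearization has positive determinant and trace $-G(\rho_+)+O(\ep)$. This trace has the sign of $g-\gh^\ep$ for a unique $\gh^\ep=\gh+O(\ep)$.

Every bounded nonconstant orbit lies in $\{\rho>\rho_-\}$. Indeed, a limit of its translates attains $\inf\rho$ at a point where $\rho'=0\le\rho''$, so $\inf\rho\ge\rho_-$, and an orbit that attains this value is constant. A periodic orbit crosses each of the transversals $(\rho_-,\rho_+)\times\{0\}$ and $(\rho_+,\infty)\times\{0\}$ exactly once.

Let $\cU$ and $\cS$ be the branches of the unstable and stable manifolds of $\p_-$ that enter $\{\rho>\rho_-\}$. They begin as graphs $\rho'=W_U(\rho)>0$ and $\rho'=-W_S(\rho)<0$ over maximal intervals $(\rho_-,\rho_U)$ and $(\rho_-,\rho_S)$. Set
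\[
\mathcal R=\{\rho_-\le\rho\le\min(\rho_U,\rho_S),\ -W_S\le\rho'\le W_U\}.
\]

\begin{lem}[Trapping region]\label{Ltrap}
The following hold.
\begin{enumerate}
\item The numbers $\rho_U\in[\rho_+,\infty]$ and $\rho_S\in[\rho_+,\infty)$ depend continuously on $(\ep,g)$.
\item The set $\mathcal R$ is forward invariant if $\rho_U\le\rho_S$ and backward invariant if $\rho_U\ge\rho_S$. It contains every periodic orbit, and it lies in a compact set $\mathcal K$ independent of $f$, $\ep$, and $g\in[0,g_\star]$.
\item We have $\cU=\cS$ if and only if $\rho_U=\rho_S$, and then $\rho_U>\rho_+$.
\end{enumerate}
\end{lem}

\begin{proof}
Along either graph, $(W^2/2)'=F\mp GW+\ep f$. Hence $W$ is bounded on bounded intervals and cannot reach zero inside $(\rho_-,\rho_+)$. For large $\rho$ we have $W_S'\le F/W_S+Ae^{-\rho}/4\mu$. This shows first that $W_S$ is bounded, and then, since $F\to-\infty$, that $\rho_S<\infty$. Continuous dependence of the graphs gives lower semicontinuity of $\rho_U$ and $\rho_S$. Upper semicontinuity follows because $F<0$ to the right of $\rho_+$, so that a small $W$ vanishes shortly afterward.

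The boundary of $\mathcal R$ consists of arcs of $\cU$ and $\cS$ and a vertical segment. The segment lies below the axis if $\rho_U<\rho_S$ and above it if $\rho_U>\rho_S$, which gives the invariance. A periodic orbit meets $(\rho_-,\rho_+)\times\{0\}\subset\mathcal R$, so it lies in $\mathcal R$. For small $\ep$ we have $|\ep f|\le1$, and $\rho_S$ is within $1$ of its value at $\ep=0$. This provides $\mathcal K$.

If $\rho_U\ne\rho_S$, then one of $\cU,\cS$ lies in $\mathcal R$ and the other does not. If $\rho_U=\rho_+$, then $\cU$ tends to $\p_+$ without spiraling, so $\p_+$ is a hyperbolic sink. Likewise $\rho_S=\rho_+$ makes it a source. These cannot both occur, and the third item follows.
\end{proof}

\subsection{Closed orbits of the shallow water equation}

\begin{prop}[Closed orbits]\label{Pclosed}
Suppose that~\eqref{SW} has a periodic orbit or that $\cU=\cS$. Then $\gh<g<8A$ and $G(\rho_-)>0$. Every periodic orbit satisfies $\oint G(\rho)\,dx>0$.
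\end{prop}

\begin{proof}
The closed curve consists of two graphs over an interval $[\rho_1,\rho_2]$ with $\rho_-\le\rho_1<\rho_+<\rho_2$. Multiplying~\eqref{SW} by $\rho'$ gives
\begin{equation}\label{energy}
\oint G(\rho)\rho'^2\,dx=0.
\end{equation}
Hence $g>0$, and the zero $\rho_0=\frac13\log(A^2/g)$ of the decreasing function $G$ lies in $(\rho_1,\rho_2)$. In particular $G(\rho_-)>0$.

\emph{Step 1 -- An algebraic identity:} Put $t=e^{\rho-\rho_0}$ and $t_\pm=e^{\rho_\pm-\rho_0}$. Then $t_-<1$, and $t_+\le1$ exactly when $g\le\gh$. For positive constants $c_0,c_1$,
\[
u(\rho):=-\int_{\rho_0}^\rho G=c_0\Big(\frac1t+\frac{t^2}2-\frac32\Big),\qquad
\frac FG=c_1\frac{(t-t_-)(t-t_+)}{t^3-1}.
\]
Each value $u>0$ is taken at two points $t_1<1<t_2$. Let $\lambda_1(u)$ and $\lambda_2(u)$ be the corresponding values of $F/G$. With $T=t_1+t_2$ we have $t_1t_2=2/T$ and $(t_2-t_1)^2=T^2-8/T$, so $T$ increases from $2$ to $\infty$ with $u$. Expanding,
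\[
\lambda_1-\lambda_2=-\frac{c_1(t_2-t_1)\,\Theta(T)}{(1-t_1^3)(t_2^3-1)},\qquad
\Theta(T)=\frac4{T^2}+T-3(t_-+t_+)+t_-t_+\Big(T^2-\frac2T\Big).
\]
The function $\Theta$ increases strictly to infinity on $[2,\infty)$, and $\Theta(2)=3(1-t_-)(1-t_+)$. Consequently there is $u_*\ge0$ such that
\begin{equation}\label{cross}
\lambda_1>\lambda_2\text{ on }(0,u_*),\qquad \lambda_1<\lambda_2\text{ on }(u_*,\infty),
\end{equation}
and $u_*=0$ exactly when $g\le\gh$.

\emph{Step 2 -- Comparison of the two sides:} The line $\rho=\rho_0$ and the axis cut the curve into four arcs. Write $|\rho'|=W_i^\pm(u)$ on them for $0\le u\le u_i:=u(\rho_i)$, where $\pm$ is the sign of $\rho'$. Then
\[
\tfrac12\big((W_i^\pm)^2\big)'=\pm W_i^\pm-\lambda_i,\qquad W_1^\pm(0)=W_2^\pm(0)>0,\qquad W_i^\pm(u_i)=0,
\]
and~\eqref{energy} becomes
\begin{equation}\label{area}
\int_0^{u_1}(W_1^++W_1^-)\,du=\int_0^{u_2}(W_2^++W_2^-)\,du.
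\end{equation}
Fix a sign and omit it from $W_i$. The difference $J=(W_2^2-W_1^2)/2$ satisfies
\begin{equation}\label{diff}
J'=\pm\frac{2J}{W_1+W_2}+\lambda_1-\lambda_2,\qquad J(0)=0.
\end{equation}
The coefficient of $J$ is integrable, because $\int_0^{u_2}du/W_2$ is the integral of $|G|$ over a finite interval of $x$. By~\eqref{cross}, a positive integrating factor times $J$ increases strictly up to $u_*$ and decreases strictly afterward.

If $u_*=0$, then for both signs $W_2<W_1$ on $(0,\min(u_1,u_2)]$. So $u_2<u_1$, and~\eqref{area} fails. Thus $g>\gh$. If $u_1\le u_2$, then $J(u_1)\ge0$, so $J>0$ on $(0,u_1)$ for both signs, and~\eqref{area} fails again. Thus $u_2<u_1$. Then $J(u_2)<0$, which forces $u_*<u_2$.

Since $\rho_0<\rho_+<\rho_2$, we conclude that $u(\rho_+)<u_2<u_1\le u(\rho_-)$. The inequality $u(\rho_+)<u(\rho_-)$ reads $gH_-H_+(H_-+H_+)<2A^2$, that is, $g<8A$.

\emph{Step 3 -- The divergence integral:} For a periodic orbit,
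\[
\oint G\,dx=\sum_\pm\Big(\int_0^{u_1}\frac{du}{W_1^\pm}-\int_0^{u_2}\frac{du}{W_2^\pm}\Big).
\]
Fix a sign again. On $(0,u_*)$ we have $W_1<W_2$. The function $\lambda_1$ is decreasing on $(0,u_1]$, because
\[
\lambda_1=c_1\,\frac{t_+-t_1}{1-t_1}\cdot\frac{t_1-t_-}{1+t_1+t_1^2}
\]
and both fractions are positive and increasing in $t_1\in(t_-,1)$. Let $\varsigma=u_1-u_2>0$. On $[u_*,u_2]$, the function $(W_2(u)^2-W_1(u+\varsigma)^2)/2$ solves an equation of the form~\eqref{diff} with source $\lambda_1(u+\varsigma)-\lambda_2(u)\le0$, and it vanishes at $u_2$. It is therefore nonnegative. Hence
\[
\int_0^{u_2}\frac{du}{W_2}<\int_0^{u_*}\frac{du}{W_1}+\int_{u_*+\varsigma}^{u_1}\frac{du}{W_1}<\int_0^{u_1}\frac{du}{W_1}.\qedhere
\]
\end{proof}

\subsection{The perturbed phase portrait}

\begin{lem}[The homoclinic threshold]\label{Lhom}
There are $\gs\in(\gh,8A)$, depending only on $\mu a$ and $A$, and $\gs^\ep=\gs+O(\ep)$, such that $\rho_U-\rho_S$ has the sign of $g-\gs^\ep$.
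\end{lem}

\begin{proof}
First let $\ep=0$. The energy $\rho'^2/2-\int_{\rho_-}^\rho F$ has derivative $-G\rho'^2$. If $g=0$, then $G>0$, and comparing the energies at the two turning points gives $\rho_U<\rho_S$. If $g\ge A^2/H_-^3$, then $G<0$ for $\rho>\rho_-$, and $\rho_U>\rho_S$. So $\rho_U-\rho_S$ has a zero.

At a zero, the loop crosses the axis transversally, say at $x=0$, so $\rho_U$ and $\rho_S$ are $C^1$ in $(\ep,g)$ nearby. Let $Y$ parametrize either separatrix with its turning point at $x=0$. Then $B=\det(\Phi(Y),\pd_gY)$ solves $B'=-GB-\pd_gG\,\rho'^2$, and $Be^{\int_0^xG}$ tends to zero at the saddle. Integration gives Melnikov's formula
\[
|F(\rho_U)|\,\pd_g(\rho_U-\rho_S)=-\int_\R e^{\int_0^xG}\,\pd_gG\,\rho'^2\,dx>0.
\]
Hence there is only one zero, $\gs$, and it lies in $(\gh,8A)$ by Proposition~\ref{Pclosed}. Rescaling $x$ by $\mu$ shows that it depends only on $\mu a$ and $A$. For small $\ep$, use the implicit function theorem near $\gs$, and the continuity in Lemma~\ref{Ltrap} on the rest of $[0,g_\star]$.
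\end{proof}

\begin{lem}[Stability of periodic orbits]\label{Lstab}
For small $\ep$, the point $\p_+$ is asymptotically stable when $g\le\gh^\ep$, and every periodic orbit of~\eqref{PSW} is hyperbolic and attracting.
\end{lem}

\begin{proof}
\emph{Step 1 -- Small orbits:} We use the Hopf normal form; see Guckenheimer and Holmes~\cite[Section 3.4]{GH}. For $(\ep,g)$ near $(0,\gh)$ there are polar coordinates $(\varrho,\vartheta)$ about $\p_+$ in which
\[
\varrho'=\varrho\big(\tau+\Lambda\varrho^2+O(\varrho^3)\big),\qquad \vartheta'=\omega_0+\omega_1\varrho^2+O(\varrho^3).
\]
Here $2\tau$ is the trace, $\omega_0\neq0$, and the coefficients are continuous in $(\ep,g)$. At $(0,\gh)$, formula (3.4.11) of~\cite{GH}, applied in Li\'enard coordinates, shows that $\Lambda$ is a positive multiple of
\[
\Big(\frac{G'F''}{F'}-G''\Big)(\rho_+)=\frac{3A}{4\mu H_+}\Big(1-\frac{H_++H_-}{H_+-H_-}\Big)<0.
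\]
This proves the first assertion. Also $\operatorname{div}(\varrho^{-2}\Phi)=2\Lambda+O(\varrho)<0$ in a fixed punctured neighborhood of $\p_+$. A periodic orbit in this neighborhood therefore has $\oint\operatorname{div}\Phi=\oint\varrho^2\operatorname{div}(\varrho^{-2}\Phi)<0$.

\emph{Step 2 -- Compactness:} Suppose there are periodic orbits with $\oint\operatorname{div}\Phi\ge0$ for a sequence of parameters tending to $(0,g)$. They lie in $\mathcal K$. Outside fixed neighborhoods of $\p_\pm$ they spend a bounded time per period, since $\rho$ is monotone on each half, and near the axis $\rho''$ is bounded away from zero with the sign of $F$. Along a subsequence, one of three cases occurs.

If the orbits approach $\p_+$, then $\p_+$ is neither a hyperbolic sink nor a hyperbolic source in the limit. So $g=\gh$ and the orbits shrink to $\p_+$, contrary to Step 1. If they stay away from both equilibria, they converge to a periodic orbit of~\eqref{SW} with $\oint G\le0$, contrary to Proposition~\ref{Pclosed}. In the remaining case they approach $\p_-$ only. Their halves then converge to arcs of $\cU$ and $\cS$ that form a loop, so $G(\rho_-)>0$ by Proposition~\ref{Pclosed}. The time spent near $\p_-$ diverges, and $\operatorname{div}\Phi\le-G(\rho_-)/2$ there. Hence $\oint\operatorname{div}\Phi\to-\infty$, a contradiction.
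\end{proof}

\begin{thm}[All bounded orbits]\label{Tportrait}
For small $\ep\ge0$, the bounded nonconstant orbits of~\eqref{PSW} lie in $\mathcal K$ and are exactly the following.
\begin{enumerate}
\item If $g\le\gh^\ep$: the orbit $\cU$, which runs from $\p_-$ to $\p_+$.
\item If $\gh^\ep<g<\gs^\ep$: one periodic orbit; the orbit $\cU$, which tends to it; and the orbits inside it, which run from $\p_+$ to it.
\item If $g=\gs^\ep$: the loop $\cU=\cS$, and the orbits inside it, which run from $\p_+$ to the loop.
\item If $g>\gs^\ep$: the orbit $\cS$, which runs from $\p_+$ to $\p_-$.
\end{enumerate}
For fixed $g\notin[\gh,\gs]$, the heteroclinic solutions $\rho^\ep$ can be translated so that
\[
|\rho^\ep-\rho^0|+|(\rho^\ep-\rho^0)'|\le C\ep e^{-|x|/C}.
\]
\end{thm}

\begin{proof}
The point $\p_+$ is either asymptotically stable or a source. By the Poincar\'e-Bendixson theorem, each limit set of a bounded orbit is therefore an equilibrium, a periodic orbit, or the loop $\cU=\cS$. The loop exists only for $g=\gs^\ep$. The trace at $\p_-$ is then $-G(\rho_-)+O(\ep)<0$, so the loop attracts from the inside; see Perko~\cite[Section 4.8]{Pe}. An orbit that spirals to or from the loop crosses the segment between the equilibria, so it lies inside. Together with Lemma~\ref{Lstab}, this gives the following dichotomy:

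\emph{A bounded orbit that is neither constant nor periodic is $\cU$, or else it comes from $\p_+$, in which case $g>\gh^\ep$.}

Apply this to a nonperiodic orbit inside a periodic one. It shows that periodic orbits require $g>\gh^\ep$, and that no periodic orbit lies inside another. In the same way, none lies inside the loop. All periodic orbits enclose $\p_+$ and lie in $\mathcal R$, so there is at most one, and there is none when $g=\gs^\ep$. The third item follows.

If $g<\gs^\ep$, then $\cU\subset\mathcal R$ and $\cU\ne\cS$, so $\cU$ tends to $\p_+$ or to a periodic orbit. The former must occur if $g\le\gh^\ep$, and the latter if $g>\gh^\ep$. The dichotomy now gives the first two items. If $g>\gs^\ep$, then $\cS\subset\mathcal R$ and $\cS\ne\cU$, so $\cS$ comes from $\p_+$. It would cross any periodic orbit, so there is none. Every bounded nonconstant orbit then tends to $\p_-$ and equals $\cS$. In all cases the listed orbits lie in $\mathcal R$.

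For the estimate, fix the value $\rho^\ep(0)$ on the local invariant manifold of $\p_-$. On the half-line facing the saddle, the estimate follows from the stable manifold theorem with parameters, since $\p_-$ does not depend on $\ep$. On the other half-line, $\pd_\ep(\rho^\ep,(\rho^\ep)')$ solves a linear equation that is exponentially stable in the direction of $\p_+$. Its source decays exponentially because $f(\p_+;\ep,g)=0$.
\end{proof}

\subsection{Fronts for the lubrication equation}\label{Slub}

Write the equation in~\eqref{lub} as $\zeta'''=f_0(\zeta)$, and regard it as a system for $Y=(\log\zeta,\zeta',\zeta'')$. By the strict convexity of $\zeta^n$, the function $f_0$ has simple zeros at $r$ and $1$, is positive between them, and is negative elsewhere. Let $\mathsf e_r$ and $\mathsf e_1$ be the two equilibria.

\begin{prop}[Persistence of fronts]\label{Plub}
Every bounded nonconstant orbit of this system runs from $\mathsf e_1$ to $\mathsf e_r$. If $M$ is large, then every vector field that is sufficiently $C^1$-close to this one on $\{|Y|_\infty\le M\}$, and vanishes at $\mathsf e_1$ and $\mathsf e_r$, has an orbit from $\mathsf e_1$ to $\mathsf e_r$ in this cube.
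\end{prop}

\begin{proof}
Consider $\zeta'''=f_0(\zeta)-\tau$ for $0\le\tau\le\tau_1$, where $\tau_1>\max f_0$. Let $\Pi_\tau=\int_1^\zeta(f_0-\tau)$. The quantity $E=\zeta'\zeta''-\Pi_\tau(\zeta)$ satisfies $E'=(\zeta'')^2$, so it increases strictly on nonconstant orbits. Thus every bounded orbit connects equilibria. For $\tau=0$, the first assertion follows from $\Pi_0(r)<\Pi_0(1)$.

The equilibria have $\zeta\in[r,1]$, so $|E|\le C$ on all bounded orbits, and $|\Pi_\tau(\zeta)|\le C$ at extrema of $\zeta$. Now $|\Pi_\tau|\to\infty$ as $\zeta\to0$ or $\zeta\to\infty$, uniformly in $\tau$. Hence $\log\zeta$ is uniformly bounded. The equation then bounds $\zeta'''$, and interpolation bounds $\zeta'$ and $\zeta''$. A large cube is therefore an isolating neighborhood for every $\tau$.

We use standard properties of the Conley index~\cite{Cn,Sa}. It is invariant under deformations that keep a neighborhood isolating. The index of a disjoint union is the wedge of the indices. A hyperbolic equilibrium with $j$ unstable directions has the pointed sphere $\Sigma^j$ as its index. Finally, attractor-repeller decompositions persist under small perturbations.

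The invariant set in the cube is empty for $\tau=\tau_1$. So its index is trivial for $\tau=0$ and for all nearby fields. For $\tau=0$ it has attractor $\mathsf e_r$ and repeller $\mathsf e_1$. The eigenvalues at these points are the cube roots of $f_0'(r)>0$ and of $f_0'(1)<0$, so both are hyperbolic, with indices $\Sigma^1$ and $\Sigma^2$. For a nearby field, the continued attractor and repeller are these same points, by hyperbolicity. If no orbit joined them, the total index would be $\Sigma^1\vee\Sigma^2$, which is not trivial.
\end{proof}

\section{Linear PDEs in a strip}\label{S3}

Two model operators will appear. The \emph{shallow operator} is
\begin{equation}\label{L1}
\cL(b,\phi)=\big(\Delta^2\phi-yb_{\xi\xi},\ \ \phi_{yy}|_{y=0},\ \ \phi_{yy}|_{y=1}+b,\ \ (\phi_{yyy}+3\phi_{\xi\xi y})|_{y=1}-3b\big).
\end{equation}
It maps $\bV=C^{2,\alpha}\times C_0^{4,\alpha}(\mathbb S)$ to $\bD=C^{0,\alpha}(\mathbb S)\times C^{2,\alpha}\times C^{2,\alpha}\times C^{1,\alpha}$. The \emph{film operator}, with $j=2$ if $\ell>0$ and $j=1$ if $\ell=0$, is
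\begin{equation}\label{L2}
\cL(d,\phi)=\big(\Delta^2\phi,\ \ \pd_y^j\phi|_{y=0},\ \ \phi_{yy}|_{y=1},\ \ (\phi_{yyy}+3\phi_{\xi\xi y})|_{y=1}-d\big).
\end{equation}
It maps $\bV=C^{1,\alpha}\times C_0^{4,\alpha}(\mathbb S)$ to $\bD=C^{0,\alpha}(\mathbb S)\times C^{4-j,\alpha}\times C^{2,\alpha}\times C^{1,\alpha}$.

\begin{prop}[Invertibility]\label{Plin}
In each case $\cL:\bV\to\bD$ is an isomorphism. There is $\nu_0>0$ such that the same holds for the spaces with norms $\|\cdot\|_\nu$, uniformly for $0\le\nu\le\nu_0$.
\end{prop}

\begin{proof}
The Dirichlet problem for the Laplacian on $\mathbb S$ is well posed in bounded H\"older spaces, by the maximum principle and the Schauder estimates~\cite[Chapter 6]{GT}. If $\phi$ vanishes on $\pd\mathbb S$, then $\Delta\phi=\phi_{yy}$ there. Solving two Dirichlet problems thus shows that
\begin{equation}\label{navier}
\phi\mapsto(\Delta^2\phi,\ \phi_{yy}|_{y=0},\ \phi_{yy}|_{y=1})
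\end{equation}
is an isomorphism from $C_0^{4,\alpha}(\mathbb S)$ to $C^{0,\alpha}(\mathbb S)\times C^{2,\alpha}\times C^{2,\alpha}$. This settles~\eqref{L2} for $j=2$, since the last equation determines $d$.

For the other cases, recall that a Fourier multiplier with $|m^{(i)}(k)|\le C_i\langle k\rangle^{\beta-i}$ for all $i$ maps the H\"older space of order $s$ to that of order $s-\beta$, when both orders are positive and not integers; see Stein~\cite[Chapter VI, Section 5.3]{St}.

For~\eqref{L1}, we use~\eqref{navier} to reduce to the case in which the first three data vanish. The Fourier transform in $\xi$ then gives
\[
\hat\phi=-\frac{\hat b}{k^2}\Big(y+\frac{ky\cosh ky}{\sinh k}-\frac{(\sinh k+k\cosh k)\sinh ky}{\sinh^2k}\Big),
\]
where the singularity at $k=0$ is removable. The last component of~\eqref{L1} becomes $-m_1(D)b$, with
\[
m_1(k)=\frac{2k(k+\sinh k\cosh k)}{\sinh^2k}.
\]
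This symbol is smooth and positive, with $m_1(0)=4$, and it equals $2|k|$ up to exponentially small terms at infinity. So $m_1(D):C^{2,\alpha}\to C^{1,\alpha}$ is an isomorphism.

For~\eqref{L2} with $j=1$, we take $\varpi=\phi_{yy}|_{y=0}$ as an unknown. The solution of~\eqref{navier} with data $(0,\varpi,0)$ has $\phi_y|_{y=0}=-m_2(D)\varpi$, with
\[
m_2(k)=\int_0^1\frac{\sinh^2ky}{\sinh^2k}\,dy=\frac{\sinh k\cosh k-k}{2k\sinh^2k}.
\]
This symbol is smooth and positive, and it equals $1/(2|k|)$ up to exponentially small terms at infinity. So $m_2(D):C^{2,\alpha}\to C^{3,\alpha}$ is an isomorphism.

Finally, conjugation by $e^{-\nu\langle\xi\rangle}$ changes $\cL$ by an operator of norm $O(\nu)$.
\end{proof}

\section{The slow and fast equations}\label{S4}

\subsection{Coordinates adapted to the depth}

Choose a unit of length $h$, and set
\[
(x,z)=h(X,Z),\qquad \eta=h\zeta,\qquad v-\gamma e_1=\frac QhU,\qquad q=\frac{\mu Q}{h^2}P.
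\]
Then $U=(-\psi_Z,\psi_X)$, where $\psi=0$ on the bed and $\psi=1$ on the surface. The dimensionless constants are
\[
R=\frac Q\mu,\qquad K=\frac{\kappa h^3}{\mu Q},\qquad \Gamma=\frac{\bar gh^3}{\mu Q},\qquad S=\frac{\bar\sigma h}{\mu Q},\qquad c=\frac{\gamma h}Q.
\]
The momentum equation is $\nabla P=\Delta U-RU\cdot\nabla U+Ke_1$, and the stress condition is $(P-\D U)N=(\Gamma\zeta-S\mathcal H(\zeta))N$. With $w=\zeta_X$, system~\eqref{NS} is equivalent to
\begin{align}
&\Delta^2\psi=RU\cdot\nabla\Delta\psi&&\text{for }0<Z<\zeta,\label{e1}\\
&(\ell/h)\psi_{ZZ}=\psi_Z-c&&\text{for }Z=0,\label{e2}\\
&(1-w^2)(\psi_{ZZ}-\psi_{XX})=4w\psi_{XZ}&&\text{for }Z=\zeta,\label{e3}\\
&(1,w)\cdot(\Delta U-RU\cdot\nabla U+Ke_1)=\frac d{dX}\Big(\Gamma\zeta-S\mathcal H(\zeta)+\frac{N\cdot\D U N}{1+w^2}\Big)&&\text{for }Z=\zeta.\label{e4}
\end{align}
Indeed,~\eqref{e1} determines $P$ up to a constant,~\eqref{e3} is the tangential stress condition, and~\eqref{e4} says that the constant can be chosen so that the normal stress condition holds.

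We pass to $\mathbb S$ by setting
\[
d\xi=dX/\zeta,\qquad y=Z/\zeta,\qquad \psi=y+\phi,\qquad \rho=\log\zeta.
\]
Then $\phi$ vanishes on $\pd\mathbb S$, we have $w=\rho_\xi$, and
\begin{equation}\label{chain}
\zeta\pd_X=\pd_\xi-yw\pd_y,\qquad \zeta\pd_Z=\pd_y,\qquad \zeta\psi_X=\phi_\xi-yw(1+\phi_y),\qquad \zeta\psi_Z=1+\phi_y.
\end{equation}
Let $\mathsf w=(w,\phi_\xi,\phi_y)$. By induction, $\zeta^i$ times any derivative of $\psi$ of order $i$ is a polynomial in $y$, $\mathsf w$, and derivatives of $\mathsf w$, with at most $i-1$ derivatives in total in each monomial. For a shear flow, $\phi=K\zeta^3(y^3-3y^2+2y)/6$.

\subsection{The shallow regime}

Assume~\eqref{shallow} and take $h=\ep$. Then $h/\ell=\ep^2a/\mu$, and up to factors $1+O(\ep^2)$ that are smooth in $\ep$,
\[
R=\frac{\ep A}\mu,\qquad K=\frac{4a\ep^2}{\mu A},\qquad \Gamma=\frac{\ep g}{\mu A},\qquad S=\frac{\ep\sigma}{\mu A},\qquad c=\frac4A.
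\]
Put $b=w_\xi$. Give weight $1$ to $\ep$ and $w$, and weight $2$ to $b$, $\phi$, and all their derivatives.

\begin{lem}[Expansion]\label{Lexp}
Equations~\eqref{e1}--\eqref{e4} are equivalent to $\cL(b,\phi)=\cN_2+\cN_3$, where $\cL$ is~\eqref{L1} and
\[
\cN_2=\Big(0,\ \ \frac{\ep^2a}\mu\Big(\zeta-\frac{4\zeta^2}A\Big),\ \ -2w^2,\ \ -6w^2+\frac{4a\ep^2}{\mu A}\zeta^3+\frac\ep\mu\Big(A-\frac gA\zeta^3\Big)w\Big).
\]
Each component of $\cN_3$ is a finite sum of monomials of weight at least $3$ in $\ep$, $\mathsf w$, and derivatives of $\mathsf w$, with coefficients smooth in $(y,\rho,w,\ep,g)$. In the four components, the total number of derivatives of $\mathsf w$ in a monomial is at most $3$, $1$, $1$, and $2$, respectively.
\end{lem}

\begin{proof}
Write $\simeq$ for equality up to terms of weight at least $3$. From~\eqref{chain},
\begin{gather*}
\zeta^2\psi_{ZZ}=\phi_{yy},\qquad \zeta^2\psi_{XZ}\simeq\phi_{\xi y}-w,\qquad \zeta^2\psi_{XX}\simeq\phi_{\xi\xi}+y(2w^2-b),\\
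\zeta^3\psi_{ZZZ}=\phi_{yyy},\qquad \zeta^3\psi_{XXZ}\simeq\phi_{\xi\xi y}+2w^2-b,\qquad \zeta^4\Delta^2\psi\simeq\Delta^2\phi-yb_{\xi\xi},
\end{gather*}
and all third derivatives of $\psi$ have weight at least $2$. Multiply~\eqref{e1} by $\zeta^4$, \eqref{e2} by $\zeta^2h/\ell$, and~\eqref{e3} by $\zeta^2$. Since $\phi_{\xi\xi}=0$ at $y=1$, this gives the first three components. After multiplication by $\zeta^3$, equation~\eqref{e4} reads
\[
-\phi_{yyy}-(\phi_{\xi\xi y}+2w^2-b)+Rw+K\zeta^3\simeq\Gamma\zeta^3w+2(\phi_{\xi\xi y}+2w^2-b),
\]
which gives the fourth. The capillary term $S\zeta^3\pd_X^2(w/\sqrt{1+w^2})$ has weight at least $3$ and contains two derivatives of $w$. The other derivative counts follow from the remark after~\eqref{chain}.
\end{proof}

Now let $\delta=\ep$, $Y=(\rho,\rho_x)$, and $V=\ep^{-2}(b,\phi)$, so that $w=\ep\zeta Y_2$. Dividing by $\ep^2$, we obtain a system of the form
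\begin{equation}\label{SF}
Y_\xi=\delta\zeta\,\mathcal A(Y,V_1),\qquad \cL V=\cM^0(Y)+\ep\cM^1(Y,V),\qquad \zeta=e^{Y_1},
\end{equation}
with $\mathcal A=(Y_2,\zeta^{-2}V_1-Y_2^2)$ and $\cM^0=\ep^{-2}\cN_2$. Conversely, the first equation in~\eqref{SF} implies $\rho_\xi=w$ and $w_\xi=\ep^2V_1$, so nothing is lost.

If $Y$ is constant and $\cM^0=(0,n_2,n_3,n_4)$, then the solution of $\cL V=\cM^0$ is independent of $\xi$, and $V_2$ is a cubic in $y$. The boundary conditions give $4V_1=n_3-n_2-n_4$, that is,
\begin{equation}\label{V0}
V_1=\zeta^2\big(Y_2^2+F(Y_1)-G(Y_1)Y_2\big).
\end{equation}

\subsection{The thin film regime}

In the setting of Theorem~\ref{T2}, write $h=h_+=\ep^3$, so that $\delta=(\kappa/\bar\sigma)^{1/3}\ep^2$. By~\eqref{RH},
\[
K=\frac{h}{r(\ell+h(1+r)/3)},\qquad c=K\,\frac{\ell(1+r)+h(1+r+r^2)/3}{h},\qquad
S=\frac K{\delta^3},\qquad \Gamma=\frac{\bar g}\kappa K,\qquad R=\frac{\kappa h^3}{\mu^2K}.
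\]
Thus $K$ is constant if $\ell=0$ and is of order $\ep^3$ if $\ell>0$. With $s=\delta X$, take
\[
Y=(\rho,\zeta_s,\zeta_{ss}),\qquad V=(\zeta^3\zeta_{sss},\ \phi/K),\qquad \mathcal A=(Y_2/\zeta,\ Y_3,\ \zeta^{-3}V_1).
\]
The first equation of~\eqref{SF} then holds, and
\[
w=\delta Y_2,\qquad w_\xi=\delta^2\zeta Y_3,\qquad w_{\xi\xi}=\delta^3(\zeta Y_2Y_3+V_1/\zeta).
\]

Multiply~\eqref{e1},~\eqref{e3}, and~\eqref{e4} by $\zeta^4/K$, $\zeta^2/K$, and $\zeta^3/K$. The capillary term contributes $V_1+O(\delta^2)$, and the force $Ke_1$ contributes $\zeta^3$. Apart from these and the constant coefficient linear terms in $V_2$, every term carries a factor $\delta$, $\delta^2/K$, or $R/K$. Each of these factors is a smooth $O(\ep)$ function. The bed condition becomes
\[
\pd_y^2V_2=\frac h{\ell K}\big(\zeta(1+K\pd_yV_2)-c\zeta^2\big)\quad\text{if }\ell>0,\qquad
\pd_yV_2=\frac{c\zeta-1}K\quad\text{if }\ell=0.
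\]
We again arrive at~\eqref{SF}, now with $\cL$ given by~\eqref{L2} and $\cM^0=(0,n_2,0,\zeta^3)$, where
\[
n_2=r\zeta-(1+r)\zeta^2\quad\text{if }\ell>0,\qquad n_2=\tfrac13\big((1+r+r^2)\zeta-r-r^2\big)\quad\text{if }\ell=0.
\]
For constant $Y$, the solution of $\cL V=\cM^0$ has $V_2=(\zeta^3+V_1)(y^3-3y^2+2y)/6$. The bed condition then gives
\begin{equation}\label{V0film}
V_1=\zeta^3f_0(\zeta),
\end{equation}
with $f_0$ as in Section~\ref{Slub}.

\subsection{The slow manifold}

We treat both regimes together. In the thin film regime the parameter $g$ is absent. Let $\bY$ be the space in which $Y_1\in C^{3,\alpha}$ and the other components of $Y$ are in $C^{2,\alpha}$. Let $\bY'$ be the corresponding space with one derivative fewer.

Each component of $\cM^0$ and $\cM^1$ is a polynomial in $V$ and its derivatives, with coefficients smooth in $(y,Y,\ep,g)$. By the derivative counts above, every factor belongs to the H\"older algebra prescribed for that component in $\bD$. In particular, the $C^{3,\alpha}$ component in the no-slip case depends only on $Y_1$. Likewise, $\zeta\mathcal A$ maps $\bY\times\bV$ to $\bY'$.

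\begin{thm}[Reduction to an ODE]\label{Tred}
Let $M\ge1$. There are $\ep_0>0$ and a $C^{10}$ function $\mathsf V(Y;\ep,g)$ with values in $\R\times C^{4,\alpha}([0,1])$, defined for all $Y$, $|\ep|\le\ep_0$, and $g\in[0,g_\star]$, with the following properties.
\begin{enumerate}
\item For $\ep=0$ and $|Y|_\infty\le M$, the component $\mathsf V_1$ is given by~\eqref{V0} or~\eqref{V0film}.
\item Let $0<\ep\le\ep_0$ and $ds=\delta\zeta\,d\xi$. Every global solution of
\begin{equation}\label{red}
Y_s=\mathcal A\big(Y,\mathsf V_1(Y;\ep,g)\big)
\end{equation}
with $|Y|_\infty\le M$ yields a solution of~\eqref{SF} with $V(\xi,\cdot)=\mathsf V(Y(\xi);\ep,g)$. Each derivative of $(Y,V)$ in $(\xi,y)$ is bounded independently of $\ep$.
\item For $0<\ep\le\ep_0$, every solution of~\eqref{SF} with $|Y|_\infty\le M$ and $\|V\|_\bV\le M$ arises in this way.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1 -- A fixed point for each initial value:} Take $\chi\in C_c^\infty(\R)$ with $\chi(t)=t$ for $|t|\le M$. Replace each $Y_i$ by $\chi(Y_i)$ in $\zeta\mathcal A$, $\cM^0$, and $\cM^1$, keeping the same notation. For an initial value $Y^0$, define
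\[
\mathcal T(Y,V)=\Big(Y^0+\delta\int_0^\xi\zeta\mathcal A(Y,V_1),\ \ \cL^{-1}\big(\cM^0(Y)+\ep\cM^1(Y,V)\big)\Big)
\]
on the convex set
\[
\mathscr B=\{(Y,V):\|Y_\xi\|_{\bY'}\le1,\ \|V\|_\bV\le M_1\}.
\]
Although $Y$ may be unbounded, $\chi$ and each of its derivatives, composed with the components of $Y$, are uniformly bounded in $\bY$. Choose $M_1\ge M$ to exceed by $1$ the resulting bound for $\cL^{-1}\cM^0(Y)$. Then $\mathcal T$ preserves $\mathscr B$ for small $\ep$.

Let $\nu_1=\nu_0/11$ and $\nu\in[\nu_1,\nu_0]$. The set $\mathscr B$ is complete for $\|\cdot\|_\nu$, and integration from $0$ is bounded from $\bY'$ to $\bY$ in these norms. By Proposition~\ref{Plin}, the linearization of $\mathcal T$ at any point of $\mathscr B$ sends $(\dot Y,\dot V)$ to a pair whose norms are at most
\begin{equation}\label{contr}
C|\delta|\big(\|\dot Y\|_\nu+\|\dot V\|_\nu\big)\qquad\text{and}\qquad C_0\|\dot Y\|_\nu+C|\ep|\,\|\dot V\|_\nu.
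\end{equation}
For small $\ep$, the map $\mathcal T$ is therefore a contraction with constant $1/2$ in each of the norms $4C_0\|Y\|_\nu+\|V\|_\nu$. It has a unique fixed point in $\mathscr B$. We define $\mathsf V(Y^0;\ep,g)=V(0,\cdot)$.

\emph{Step 2 -- Smoothness:} The weighted norms satisfy $\|uu'\|_{\nu+\nu'}\le C\|u\|_\nu\|u'\|_{\nu'}$, and all derivatives of the nonlinearities are multilinear with coefficients bounded on $\mathscr B$. By Taylor's formula, the Picard iterates started from $(Y^0,0)$ depend smoothly on $(Y^0,\ep,g)$ in every norm $\|\cdot\|_\nu$ with $0<\nu\le\nu_0$.

Consider a derivative of order $i\le11$ of an iterate with respect to $(Y^0,\ep,g)$. It equals the linearization of $\mathcal T$ applied to the same derivative of the preceding iterate, plus multilinear expressions in lower derivatives whose orders sum to at most $i$. By induction on $i$, these expressions are bounded in $\|\cdot\|_{i\nu_1}$, uniformly over the iterates. The linearization has norm at most $1/2$ there, so the derivatives of order $i$ are uniformly bounded in $\|\cdot\|_{i\nu_1}$ as well. The iterates converge locally uniformly in the parameters, so by interpolation they converge in $C^{10}$ with values in the space of weight $\nu_0$. Hence $\mathsf V$ is $C^{10}$.

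\emph{Step 3 -- The three items:} When $\ep=0$, the fixed point has $Y\equiv Y^0$ and $V=\cL^{-1}\cM^0(Y^0)$. This is the first item.

A translate of a fixed point is again a fixed point in $\mathscr B$, for a different initial value. By uniqueness, $V(\xi,\cdot)=\mathsf V(Y(\xi);\ep,g)$ for every $\xi$. So $Y$ solves~\eqref{red} with the cutoff inserted. By uniqueness for ODEs, any solution of~\eqref{red} that stays in the cube coincides with the $Y$ of a fixed point, and the cutoff is inactive along it. This gives the solution in the second item.

For a solution as in the third item, the first equation of~\eqref{SF} gives $\|Y_\xi\|_{\bY'}\le C\delta\le1$. So the solution lies in $\mathscr B$ and is the fixed point.

\emph{Step 4 -- Regularity:} Let $(\dot Y,\dot V)$ be a difference quotient in $\xi$ of a solution that stays in the cube. In unweighted norms,~\eqref{SF} gives
\[
\|\dot Y\|_\bY\le C\|\dot Y\|_{L^\infty}+C\delta\big(\|\dot Y\|_\bY+\|\dot V\|_\bV\big),\qquad
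\|\dot V\|_\bV\le C\|\dot Y\|_\bY+C\ep\|\dot V\|_\bV.
\]
Since $\|\dot Y\|_{L^\infty}\le C$, absorption bounds $\pd_\xi(Y,V)$ in $\bY\times\bV$. Higher derivatives in $\xi$ solve the same linearized system, with sources that are polynomial in lower derivatives. So the argument iterates with the same $\ep_0$. Finally,~\eqref{e1} can be solved for $\pd_y^4\phi$, whose coefficient is $(1+y^2w^2)^2$. Differentiating this relation bounds all derivatives in $y$.
\end{proof}

\section{Analysis of traveling waves}\label{S5}

\subsection{A priori estimates}

In this subsection we assume~\eqref{shallow} and fix $L$ and $g_\star$. Constants may depend on both. For a wave in $\mathscr W_L$, we have $|U|+|\nabla U|+|\psi|+\zeta\le C$. Also $\zeta\ge1/C$, because $\int_0^\zeta\psi_Z\,dZ=1$.

\begin{lem}[Waves are locally close to plug flow]\label{Lplug}
As $\ep\to0$, we have $\|\mathsf w\|_{L^\infty}\to0$, uniformly over $\mathscr W_L$ and $g\in[0,g_\star]$.
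\end{lem}

\begin{proof}
By translation invariance it suffices to work at $X=0$.

\emph{Step 1 -- The strain is small:} Let $\theta=e^{-\sqrt\ep\langle X\rangle}$, so that $|\theta'|+|\theta''|\le C\sqrt\ep\,\theta$. The field $\Psi=\theta U+\theta'\psi e_2$ is divergence free and tangent to the bed, and $\Psi\cdot N=\theta'$ on the surface. Testing the momentum equation with $\Psi$ gives
\[
\frac12\iint\D U:\D\Psi=\iint(Ke_1-RU\cdot\nabla U)\cdot\Psi-\int_\R\big(\Gamma\zeta-S\mathcal H(\zeta)\big)\theta'\,dX-\frac h\ell\int_{Z=0}\theta\,U_1(U_1+c)\,dX.
\]
The curvature is the derivative of $w/\sqrt{1+w^2}$, which is bounded by $1$, so we integrate that term by parts. The right side is then at most $C\ep\int\theta\le C\sqrt\ep$. Since $|\D\Psi-\theta\D U|\le C\sqrt\ep\,\theta$, Young's inequality yields
\[
\iint\theta\,|\D U|^2\le C\sqrt\ep.
\]

\emph{Step 2 -- Compactness:} Take any sequence of waves with $\ep\to0$, and let $\zeta_0=\min_{|X|\le1}\zeta$. On $[-1,1]\times[0,\zeta_0]$ the fields $U$ are uniformly Lipschitz. By Step 1, every subsequential limit is a rigid motion. It is tangent to the bed, so it is a constant multiple of $e_1$. Since $\psi=1$ at some point of the top side of the rectangle, $U=-e_1/\zeta_0+o(1)$ uniformly on the rectangle.

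In particular $\psi(X,\zeta_0)=1+o(1)$ and $\psi_Z(X,\zeta_0)=1/\zeta_0+o(1)$ for $|X|\le1$. If $\zeta(X)=\zeta_0+t$, then Taylor's formula in $Z$ gives
\[
1=\psi(X,\zeta_0+t)\ge1-o(1)+t/\zeta_0-Ct^2.
\]
So either $t=o(1)$ or $t\ge1/C$. As $\zeta$ is continuous and attains $\zeta_0$, the first alternative holds on all of $[-1,1]$. Thus $\zeta U=-e_1+o(1)$ in the whole fluid region over this interval. On the surface $w=U_2/U_1$, so $w=o(1)$. By~\eqref{chain}, also $\nabla\phi=o(1)$.
\end{proof}

\begin{prop}[Waves vary slowly]\label{Papriori}
There is $M$ such that, for small $\ep$, every wave in $\mathscr W_L$ satisfies $|Y|_\infty\le M$ and $\|V\|_\bV\le M$.
\end{prop}

\begin{proof}
Let $m=\|w\|_{L^\infty}$, $\beta=\|(b,\phi)\|_\bV$, and $\theta=\ep+\|\mathsf w\|_{L^\infty}$. The number $\beta$ is finite by the definition of a wave, and $\theta$ is small by Lemma~\ref{Lplug}.

\emph{Step 1 -- A tame estimate:} Every monomial in $\cN_2+\cN_3$ has at least two factors, counting $\ep$ as a factor. By Lemma~\ref{Lexp} and the identity $\rho_\xi=w$, its norm in $\bD$ involves at most $3+\alpha$ derivatives of $\mathsf w$ in total. Apply the interpolation inequality
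\[
\|\mathsf w\|_{C^t}\le C\|\mathsf w\|_{L^\infty}^{1-t/(3+\alpha)}\|\mathsf w\|_{C^{3,\alpha}}^{t/(3+\alpha)},\qquad 0\le t\le3+\alpha,
\]
to each factor. The exponents of the high norm sum to at most one, so
\[
\beta\le C\|\cN_2+\cN_3\|_\bD\le C\theta\big(\ep+\|\mathsf w\|_{C^{3,\alpha}}\big)\le C\theta(\ep+m+\beta).
\]
Absorption gives $\beta\le C\theta(\ep+m)$. Then $\theta\le C(\ep+m+\beta)\le C(\ep+m)$, and hence
\begin{equation}\label{quad}
\beta\le C(\ep+m)^2.
\end{equation}

\emph{Step 2 -- The slope is of order $\ep$:} By~\eqref{quad}, both $\cN_3$ in $\bD$ and $\pd_\xi\cN_2$ in $C^{1,\alpha}$ are $O((\ep+m)^3)$. Therefore
\[
\|\cN_2+\cN_3-\cN_2|_{\xi=0}\|_{\nu_0}\le C(\ep+m)^3.
\]
The frozen datum $\cN_2|_{\xi=0}$ is a constant of size at most $C(\ep^2+w(0)^2)$. Proposition~\ref{Plin} thus bounds $b(0)$, and by translation invariance
\[
|w_\xi|\le C\mathcal E\quad\text{on }\R,\qquad\text{where }\mathcal E=\ep^2+m^3+w^2.
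\]
It follows that $|(\log\mathcal E)_\xi|\le C|w|=C|\rho_\xi|$. On each component of $\{w\ne0\}$, the function $\rho$ is monotone and bounded, so $\int|w|\le C$ and $\inf|w|=0$ there. Consequently $\mathcal E\le C(\ep^2+m^3)$ everywhere. Thus $m^2\le C(\ep^2+m^3)$, and since $m$ is small, $m\le C\ep$. By~\eqref{quad}, $\beta\le C\ep^2$. These are the asserted bounds.
\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorem~\ref{T1}]
Choose $M$ as in Proposition~\ref{Papriori}, and so large that the cube $\{|Y|_\infty\le M\}$ contains the set $\mathcal K$ of Lemma~\ref{Ltrap}. Apply Theorem~\ref{Tred}, in which now $s=x$. By~\eqref{V0}, equation~\eqref{red} agrees on the cube with~\eqref{PSW}, where $f$ is a cutoff times
\[
\ep^{-1}e^{-2\rho}\big(\mathsf V_1(\cdot\,;\ep,g)-\mathsf V_1(\cdot\,;0,g)\big).
\]
This function is $C^9$. For large $L$ the two shear flows belong to $\mathscr W_L$, so they correspond to equilibria of~\eqref{red}. Hence $f$ vanishes at $\p_\pm$ for $\ep>0$, and by continuity for $\ep=0$. Section~\ref{S2} therefore applies.

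By Proposition~\ref{Papriori} and the third item of Theorem~\ref{Tred}, every wave in $\mathscr W_L$ corresponds to a bounded orbit of~\eqref{PSW}, and it is determined by that orbit. Conversely, every bounded orbit lies in $\mathcal K$ by Theorem~\ref{Tportrait}, so it gives a wave by the second item of Theorem~\ref{Tred}. For this wave $w=O(\ep)$, while $b$, $\phi$, and their derivatives are $O(\ep^2)$. By~\eqref{chain},
\[
U=-e_1/\zeta+O(\ep),\qquad \nabla U=O(\ep),\qquad P_Z=O(\ep^2),
\]
and the normal stress condition gives $P=\Gamma\zeta-2w/\zeta^2+O(\ep^2)$. In the original variables,
\begin{equation}\label{final}
v=(4-A/\zeta)e_1+O(\ep),\qquad \ep\nabla v=O(\ep),\qquad q=g\zeta-2\mu A\zeta_x/\zeta^2+O(\ep).
\end{equation}
Hence, for small $\ep$, the wave lies in $\mathscr W_L$ provided that $L$ exceeds a constant determined by $\mathcal K$.

We have shown that $\mathscr W_L$ is in bijection with the set of bounded orbits. The fixed point in the proof of Theorem~\ref{Tred} depends continuously on $Y^0$ in a weighted norm. So convergence of an orbit to an equilibrium, a periodic orbit, or the loop implies the corresponding convergence of $(\eta,v,q)$. The four cases now follow from Theorem~\ref{Tportrait}, and the bounds on $\gs$ from Lemma~\ref{Lhom}. Estimate~\eqref{limit} follows from~\eqref{final} and the last assertion of Theorem~\ref{Tportrait}.
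\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
If $A\le g/8$, then $g\ge8A>\gs$, so $g>\gs^\ep$ for small $\ep$. If $g<8$, then $g<\gh$ for $A$ near $1$, since $\gh\to8$ as $A\to1$. Apply Theorem~\ref{T1} in each case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
For the two shear flows, $V=(0,\zeta^3(y^3-3y^2+2y)/6)$ with $\zeta\in\{r,1\}$. Choose $M$ larger than the norms of these functions and large enough for Proposition~\ref{Plub}, and apply Theorem~\ref{Tred} in the thin film regime. By its third item, the vector field of~\eqref{red} vanishes at $\mathsf e_1$ and $\mathsf e_r$. By~\eqref{V0film}, it converges in $C^1$ on the cube to that of the lubrication equation as $\ep\to0$.

Proposition~\ref{Plub} provides an orbit from $\mathsf e_1$ to $\mathsf e_r$ in the cube, and Theorem~\ref{Tred} lifts it to a wave. As in the preceding proof, this wave converges to the shear flows of heights $h$ and $rh$ at $-\infty$ and $+\infty$. So it is a surging bore.

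Finally, translate the profiles so that $\zeta(0)=(1+r)/2$. By the Arzel\`a-Ascoli theorem, subsequences converge locally uniformly to bounded nonconstant orbits of the lubrication equation. These satisfy~\eqref{lub} by Proposition~\ref{Plub}.
\end{proof}

\end{document}
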